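\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{method}{Method}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rae}{\mathbb R_{\mathrm{an},\exp}}
\newcommand{\Ran}{\mathbb R_{\mathrm{an}}}
\newcommand{\dcl}{\operatorname{dcl}}

\begin{document}
\title[Desingularization for flat nonlinearities]{Desingularization of planar systems with flat nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finitely many charts always suffice to resolve a family of planar vector fields, even when hyperbolicity is lost beyond all algebraic orders. The result covers every family built from restricted analytic functions, exponentials and logarithms, with any number of parameters and without assumptions of genericity or compactness. In each chart the system is either linear up to an integrable error or a normally hyperbolic strip. We use the charts (a) to describe the transition maps up to bounded distortion and (b) to prove that at most $C/\delta$ limit cycles have a characteristic exponent of absolute value at least $\delta$, uniformly in the parameters. For polynomial and power-law systems, $C$ depends only on the number of monomials.
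\end{abstract}
\maketitle

\section{Introduction}
Consider a planar slow-fast system
\begin{align}
x'=\varepsilon f(x,y,\varepsilon),\qquad y'=g(x,y,\varepsilon),\qquad 0<\varepsilon\ll1 .\label{eq.sf}
\end{align}
For $\varepsilon=0$ the \emph{critical manifold} $\{g=0\}$ consists of equilibria, with nontrivial eigenvalue $\partial_yg$. Compact pieces on which this eigenvalue is nonzero persist as slow manifolds \cite{Fen}. Where it vanishes to finite order, the standard tool is the blowup method of Dumortier and Roussarie \cite{DR} and of Krupa and Szmolyan \cite{KS}. One covers the degenerate region by charts in which, after a change of time, the flow is regular or has regained some hyperbolicity. Kuehn \cite{Kue} applied this to unbounded critical manifolds.

Blowup rescales by powers, so it cannot remove a factor such as $e^{-1/y}$. Such \emph{flat} terms come from Arrhenius kinetics, friction laws, transistor models and regularization by $\tanh$. Kristiansen \cite{Kri} proposed to adjoin the flat term as a new variable and to blow up in the larger space. This has succeeded for a $\tanh$-regularized fold and an aircraft model \cite{Kri}, for an earthquake model \cite{BBK}, and for electronic oscillators \cite{JKSW}. In each case the variables and the blowups were found by hand. A general framework was left as a problem in \cite{Kri}. The basic question is whether finitely many charts always suffice, and what the system looks like in them. We answer this question for planar systems.

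The general results that we know of require analyticity. Denkowska and Roussarie \cite{DeR} proposed a desingularization scheme for analytic planar families. Panazzolo treated nilpotent singularities in such families \cite{Pan1} and analytic vector fields in dimension three \cite{Pan2}. The recent manuscript \cite{OAI} reduces polynomial vector fields of a given degree to finitely many passage models by subanalytic preparation. None of these results allows flat terms.

A good test of a desingularization theorem is whether it gives information on limit cycles that is uniform in the parameters. The main theorem of \cite{OAI} bounds the number of limit cycles of a polynomial vector field in terms of the degree, as asked in Hilbert's 16th problem. We know of no general upper bound for systems with exponential terms. Even for a single such vector field, finiteness belongs to a conjecture stated in \cite[Conjecture 6]{Sp2}. The \emph{fewnomial} version of Hilbert's problem asks for a bound in terms of the number of monomials, whatever the exponents \cite[Section 4.6]{BHMR}, \cite{GS}. It also belongs to this class, since $x^\alpha=e^{\alpha\ln x}$. We prove a uniform bound in all these settings for the cycles whose multipliers stay away from $1$.

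\subsection{Overview}
We keep the idea of \cite{Kri} of adjoining the flat terms as variables, and add a rule for choosing the coordinates. The rule is applied in one asymptotic regime at a time. A compactness argument then shows that finitely many charts cover all regimes.

\begin{method}\label{method}
Fix an asymptotic regime of the variables and the parameters.
\begin{itemize}
\item[Step 1:] Adjoin all exponentials and logarithms that occur in the system. The resulting quantities have only finitely many independent orders of magnitude.
\item[Step 2:] Among the quantities whose order of magnitude changes along the flow, take one that changes most slowly. Use its logarithm $\tau$ as time.
\item[Step 3:] Compare the same quantities along the curves $\tau=\mathrm{const}$, and select a second coordinate $w$ by an extremal rule. This gives an equation $dw/d\tau=\varphi(\tau,w)$.
\item[Step 4:] If this equation is not linear up to an integrable error, then $\varphi$ is close to a quadratic polynomial in $w$. Rescale a strip around a simple root.
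\end{itemize}
\end{method}

In section~\ref{sec.charts} we look at a model problem and then prove that the method always succeeds (Theorem~\ref{thm.charts}). In section~\ref{sec.trans} we deduce that transition maps are given by Pfaffian functions up to uniformly bounded distortion (Theorem~\ref{thm.trans}). Section~\ref{sec.cycles} contains the bound on limit cycles (Theorem~\ref{thm.cycles}). Appendix~\ref{appA} states the results from o-minimality that we use, and Appendix~\ref{appB} proves a lemma on compositions of interval maps. We make no use of \cite{OAI}.

\section{Charts for flat slow manifolds}\label{sec.charts}
\subsection{A model problem}
Up to scaling, the $\tanh$-regularized fold of \cite[Section 3]{Kri} is
\begin{align}
\varepsilon\frac{dy}{dx}=x+e^{-y}.\label{eq.model}
\end{align}
The critical manifold $y=-\ln(-x)$, $x<0$, has the eigenvalue $-e^{-y}$, which is flat as $y\to\infty$. Fix $\nu\in(0,\frac12]$ and put $\kappa=\nu/4$. The substitution $y=-\ln(-x)+\kappa(2w-1)$ gives
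\begin{align*}
\frac{dw}{dx}=\varphi(x,w)=\frac1{2\kappa}\left(\frac x\varepsilon\big(1-e^{-\kappa(2w-1)}\big)+\frac1x\right).
\end{align*}
For $0\le w\le1$ the derivative $\varphi_w$ equals $x/\varepsilon$ up to a relative error $\nu$. For $x<-\sqrt{\varepsilon/\kappa}$ the flow enters this strip through both edges. The strip therefore traps a slow manifold up to $x=\mathcal O(\sqrt\varepsilon)$.

A different picture holds in the region $x>0$, $e^{-y}<\nu x$. There the function $V=-e^{-y}/x$ satisfies $|V|<\nu$, and along orbits $dV/dx>e^{-y}/\varepsilon$. Since $-e^{-y}/\varepsilon$ is the coefficient of the variational equation, the total contraction in this region is small, uniformly in $\varepsilon$.

The model is special, because it is linear in $e^y$. We will show that these two pictures are nevertheless the only ones needed for any system.

\subsection{Setup}
A set or function is \emph{definable} if it is definable, with real parameters, in the structure $\Rae$. This means that it is obtained from polynomials, from $\exp$, and from restrictions of analytic functions to compact boxes, using equations, inequalities, Boolean operations and projections. Examples are $\ln$, $\tanh$, $\arctan$, and the maps $(y,\varepsilon)\mapsto e^{y/\varepsilon}$ and $(x,\alpha)\mapsto x^\alpha$. The structure is o-minimal \cite{DMM}. We use the standard consequences, such as $C^r$ cell decomposition and uniform finiteness, without comment \cite{vdD}.

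Throughout, $\Omega\subset\R^m\times\R^2$ is a definable set with open fibres $\Omega_\lambda\subset\R^2$, and
\begin{align}
X_\lambda=P(\lambda,x,y)\,\partial_x+Q(\lambda,x,y)\,\partial_y\label{eq.X}
\end{align}
has definable coefficients that are $C^1$ in $(x,y)\in\Omega_\lambda$. We call this a \emph{definable family}. No continuity in $\lambda$ is required. In \eqref{eq.sf} the number $\varepsilon>0$ is one component of $\lambda$. We write $\Omega^*$ for the set where $X\ne0$.

A \emph{chart} is a definable set $U\subset\Omega^*$ with open fibres, together with a definable map $(\tau,w):U\to\R^2$. For each $\lambda$ we require that this map is a $C^2$ diffeomorphism from $U_\lambda$ onto an open set $W_\lambda$, and that $X\tau$ has no zeros. The orbits in the chart then satisfy
\begin{align}
\frac{dw}{d\tau}=\varphi(\tau,w),\qquad \varphi=\frac{Xw}{X\tau}.\label{eq.phi}
\end{align}
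We usually suppress $\lambda$, and write $dV/d\tau=V_\tau+\varphi V_w$ for the derivative along orbits.

\begin{definition}\label{def.types}
Let $0<\nu\le\frac12$.
\begin{itemize}
\item[(L)] A chart is of \emph{type L} if there are definable families of continuous functions $b(\tau)$ and $C^1$ functions $V(\tau,w)$ such that, on $W_\lambda$,
\begin{align*}
|\varphi_w-b(\tau)|<\frac{dV}{d\tau},\qquad |V|\le\nu .
\end{align*}
\item[(H)] A chart is of \emph{type H} if $W_\lambda=J_\lambda\times(0,1)$ for an open interval $J_\lambda$, the function $\varphi$ extends as a $C^2$ function to $J_\lambda\times[0,1]$, and there is a definable family of continuous functions $\ell(\tau)\neq0$ such that
\begin{align*}
|\varphi_w-\ell|\le\nu|\ell|,\qquad|\varphi_{ww}|\le\nu|\ell|,\qquad\frac{\varphi(\tau,0)}{\ell(\tau)}<0<\frac{\varphi(\tau,1)}{\ell(\tau)} .
\end{align*}
\end{itemize}
\end{definition}

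In type L, the derivative of the flow from $\tau_0$ to $\tau_1$ equals $\exp\int_{\tau_0}^{\tau_1}b\,d\tau$ up to a factor between $e^{-2\nu}$ and $e^{2\nu}$. This holds for every orbit segment in the chart, however long it is and however large $b$ is. In type H, division by $|\ell|$ gives a strip with normal rate close to $\pm1$, which is invariant in one direction of time.

\subsection{Main result}
\begin{theorem}\label{thm.charts}
Let $X_\lambda$ be a definable family and $0<\nu\le\frac12$. Then $\Omega^*$ is covered by finitely many charts, each of type L or of type H.
\end{theorem}

The same finite list of charts serves for all $\lambda$. The charts reach all the way to the equilibria, to the boundary of $\Omega_\lambda$ and to infinity.

\subsection{Proof of Theorem~\ref{thm.charts}}
Suppose that no finite set of charts covers $\Omega^*$. By the compactness theorem of logic, some elementary extension of $\Rae$ then contains a point $p=(\lambda,x,y)$ of $\Omega^*$ that lies in no chart of either type. Such a point is the precise meaning of an asymptotic regime in Method~\ref{method}. We therefore fix $p$, assume that
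\begin{align}
p\text{ lies in no chart of type L},\tag{$*$}\label{eq.star}
\end{align}
and construct a chart of type H that contains $p$.

For a tuple $a$, let $\dcl(a)$ be the set of values at $a$ of definable functions. It is an elementary substructure. Put
\begin{align*}
M=\dcl(\lambda),\qquad K=\dcl(\lambda,x,y).
\end{align*}

\begin{lemma}\label{lem.generic}
The point $p$ lies in no definable set whose fibres have dimension at most one.
\end{lemma}
\begin{proof}
Otherwise it lies in a definable subset of $\Omega^*$ whose fibres are single points or open $C^1$ arcs. At each point of an arc, one of the functions $x$, $y$, $x+y$ has a differential that vanishes neither on $X$ nor on the tangent. After subdividing, we may assume that one such function $\tau$ works on all fibres. Let $w$ be a linear function independent of $\tau$.

An arc is a graph $w=c(\tau)$ over an open interval $J_\lambda$, and we put $b(\tau)=\varphi_w(\tau,c(\tau))$. For a single point we let $b$ be the value of $\varphi_w$ there and put $J_\lambda=\R$. The conditions
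\begin{align*}
X\tau\ne0,\qquad\tau\in J_\lambda,\qquad|\varphi_w-b(\tau)|<\frac{\nu}{2(1+\tau^2)}
\end{align*}
define an open neighborhood of the fibre. This is a chart of type L with $V=\frac\nu2\arctan\tau$, contrary to \eqref{eq.star}.
\end{proof}

By Lemma~\ref{lem.generic}, any finitely many definable functions are as smooth in $(x,y)$ as we wish on a definable set $U\ni p$ with open fibres. Every first-order relation that holds at $p$ holds on $U$ after shrinking. If two functions have nonzero Jacobian at $p$, we can also arrange that they define a diffeomorphism on each fibre of $U$. In particular $\partial_x$ and $\partial_y$ act on $K$, vanish on $M$, and obey the chain rule. By a \emph{derivation} we mean a nonzero $K$-linear combination of them.

For $a,b\in K$ write $a\preceq b$ if $|a|\le n|b|$ for some $n\in\mathbb N$, and $a\prec b$ if $n|a|<|b|$ for all $n\in\mathbb N$. Write $a\asymp b$ if $a\preceq b\preceq a$, and $a\sim b$ if $a-b\prec b$. Every $a\preceq1$ differs from a real number by an element $\prec1$. For a derivation $\partial$ we define the set of \emph{integrable} elements
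\begin{align*}
I(\partial)=\{a\in K:\ a\preceq\partial V\text{ for some }V\in K\text{ with }V\preceq1\}.
\end{align*}
The following properties are immediate.
\begin{itemize}
\item $I(\partial)$ is an additive group. If $a\in I(\partial)$ and $b\notin I(\partial)$, then $a\prec b$.
\item If $g\asymp1$, then $\partial g/g\in I(\partial)$.
\item If $c\notin I(\partial)$, then all elements of $I(c^{-1}\partial)$ are $\prec1$.
\end{itemize}

\begin{lemma}\label{lem.L}
Let $\tau,w\in K$ have nonzero Jacobian, with $X\tau\ne0$. Put $D=X/(X\tau)$ and $\varphi=Dw$. Then $\varphi_w-b\notin I(D)$ for every $b\in\dcl(\lambda,\tau)$.
\end{lemma}
\begin{proof}
Suppose $\varphi_w-b\preceq DV$ with $V\preceq1$. We may assume $DV\ne0$, since otherwise $V=\arctan\tau$ will do. Multiplying $V$ by an integer gives $|\varphi_w-b|<DV$. Subtracting a real number gives $|V|\le\nu$. These inequalities hold on a definable set $U\ni p$ as above, which is then a chart of type L. This contradicts \eqref{eq.star}.
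\end{proof}

We now follow the steps of Method~\ref{method}.

\subsection*{Step 1}
Let $F$ be a field with $M\subset F\subset K$. The $\asymp$-classes of $F^\times$ form a group. We say that $F$ has \emph{finite rank} if this group, modulo the classes of $M^\times$, has finite rational rank.

\begin{lemma}\label{lem.rank}
There is a field $F$ of finite rank that contains $x,y,P,Q$ and is closed under $\partial_x$ and $\partial_y$. For $g\in F$, the field $F(e^g)$ has the same properties.
\end{lemma}

The proof is in Appendix~\ref{appA}. We use finite rank only through the next lemma.

\begin{lemma}\label{lem.finite}
For any derivation $\partial$, those elements $\partial g/g$ with $g\in F^\times$ that lie outside $I(\partial)$ fall into finitely many $\asymp$-classes.
\end{lemma}
\begin{proof}
Suppose that $\partial g_1/g_1,\dots,\partial g_r/g_r$ lie outside $I(\partial)$ and in different classes. For a product $g=\prod g_i^{n_i}$ with integer exponents, not all zero, $\partial g/g$ is $\asymp$ to one of them. Hence $\partial g/g\notin I(\partial)$, and $g$ is not $\asymp$ to an element of $M$. So $r$ is at most the rank.
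\end{proof}

\subsection*{Step 2}
After interchanging $x$ and $y$ if necessary, we have $P\ne0$. After replacing $x$ by $1/x$ if necessary, we also have $x\preceq1$. Put $D_1=X/(Xx)$ and $f=D_1y\in F$. By Lemma~\ref{lem.L},
\begin{align*}
f_y=D_1(xf_y)-xD_1f_y\notin I(D_1).
\end{align*}
Thus $D_1g\notin I(D_1)$ for $g=xf_y$ or for $g=f_y$. We replace $F$ by $F(e^g)$. Now there are elements $t\in F^\times$ with $D_1t/t\notin I(D_1)$. By Lemma~\ref{lem.finite} we can choose one for which $D_1t/t$ is minimal with respect to $\preceq$. Put
\begin{align*}
\tau=\ln|t|,\qquad D=\frac{X}{X\tau},\qquad I=I(D),\qquad N=\dcl(\lambda,\tau).
\end{align*}
The partial derivatives of $\tau$ lie in $F$, so $D$ maps $F$ to itself. All elements of $I$ are $\prec1$. On $N$ the derivation $D$ is $d/d\tau$, which we denote by a prime. We call $a\in F^\times$ \emph{stationary} if $Da/a\in I$. By the choice of $t$, every other $a\in F^\times$ satisfies $Da/a\succeq1$.

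\begin{lemma}\label{lem.time}
Let $a\in F^\times$.
\begin{itemize}
\item[(i)] If $a\prec1$ and $a$ is not stationary, then $|a|^{1/2}\in I$, and hence $a\in I$.
\item[(ii)] If $a\notin I$, then $Da/a\prec a$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), note that $D|a|^{1/2}=\frac12|a|^{1/2}Da/a\succeq|a|^{1/2}$. For (ii), suppose first that $a\succeq1$. Then $D(1/a)\in I$, so $Da/a^2\prec1$. If $a\prec1$, then $a$ is stationary by (i), so $Da/a\in I$ while $a\notin I$.
\end{proof}

\subsection*{Step 3}
The derivation $E=\tau_y\partial_x-\tau_x\partial_y$ maps $F$ to itself and vanishes on $N$. If $Ew\ne0$, then $(\tau,w)$ are coordinates, and in these coordinates $\partial_w=E/(Ew)$. Each element of $K$ is then the value at $w$ of an $N$-definable function of one variable. Since $w\notin N$, an $N$-definable condition that holds at $w$ holds on an open interval around $w$ with endpoints in $N\cup\{\pm\infty\}$. We call such an interval an \emph{$N$-interval}.

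We call $g\in K^\times$ \emph{steep} if it is not $\asymp$ to any element of $N$. If $g$ is not steep, then $g\sim c$ for some $c\in N^\times$.

\begin{lemma}\label{lem.steep}
An element $g\in K^\times$ is steep if and only if $Eg/g\notin I(E)$.
\end{lemma}
\begin{proof}
If $g\asymp c\in N^\times$, then $Eg/g=E(g/c)/(g/c)\in I(E)$. Conversely, let $|Eg/g|\le n|EV|$ and $|V|\le n$. Choose any $w$ with $Ew\ne0$. On some $N$-interval around $w$ these inequalities hold, $g$ has no zeros, and $V$ is monotone. There $\ln|g|$ varies by at most $2n^2$. Hence $g$ is $\asymp$ to its value at a point of $N$ in the interval.
\end{proof}

\begin{lemma}\label{lem.stat}
No element of $F^\times$ is both steep and stationary. Consequently every steep $q\in F$ with $q\prec1$ lies in $I$.
\end{lemma}
\begin{proof}
Suppose that there are steep stationary elements. By Lemmas~\ref{lem.finite} and~\ref{lem.steep} we can choose one, $g$, with $Eg/g$ maximal. Put $w=\ln|g|$. Then $\varphi=Dw\in F\cap I$, and all elements of $I(\partial_w)$ are $\prec1$. We show that $\varphi_w\in I$, which contradicts Lemma~\ref{lem.L}. We may assume $\varphi\ne0$.

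If $\varphi$ is not stationary, then $|\varphi|^{1/2}\in I$ by Lemma~\ref{lem.time}(i), and
\begin{align*}
\varphi_w=\pm2|\varphi|^{1/2}\,\partial_w|\varphi|^{1/2}\prec|\varphi|^{1/2}.
\end{align*}
If $\varphi$ is stationary, then $\varphi_w/\varphi\preceq1$. This follows from the maximality of $g$ when $\varphi$ is steep, and from Lemma~\ref{lem.steep} when it is not. In both cases $\varphi_w\in I$.

The last assertion now follows from Lemma~\ref{lem.time}(i).
\end{proof}

We can now choose the second coordinate. If $F$ has no steep elements, let $w$ be one of $x,y$ with $Ew\ne0$. Otherwise let $w=\ln|g|$, where $g\in F$ is steep and $Eg/g$ is minimal. In the second case
\begin{align}
V_w\prec1\ \text{ for all }V\preceq1,\qquad\quad q_w/q\succeq1\ \text{ for all steep }q\in F.\label{eq.w}
\end{align}
In both cases $\partial_w$ maps $F$ to itself. Put $\varphi=Dw$ and $\psi=\varphi_w$. These lie in $F$, and Lemma~\ref{lem.L} says that $\psi\notin N+I$.

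\begin{lemma}\label{lem.nosteep}
There are no $b\in N$ and steep $q\in F$ with $\psi-b\asymp q$.
\end{lemma}
\begin{proof}
If $q\prec1$, then $q\in I$ by Lemma~\ref{lem.stat}, and $\psi\in N+I$. So $q\succ1$. Put $V=1/q$. Since $D=\partial_\tau+\varphi\partial_w$, we have
\begin{align*}
\psi V_w=\partial_w(DV)-D(V_w).
\end{align*}
Both $D$ and $\partial_w$ map elements $\preceq1$ to elements $\prec1$, so the right hand side is $\prec1$. By \eqref{eq.w} we have $V_w\succeq1/q$. Therefore $\psi\prec q$. But then $b\asymp q$, which is impossible for a steep $q$.
\end{proof}

\begin{lemma}\label{lem.quad}
There is $k\in N^\times$ with $\psi_w\sim k$.
\end{lemma}
\begin{proof}
Put $a=\psi_w\in F$. If $a=0$, then $\psi\in N$, which is excluded. Suppose that $a$ is steep. By \eqref{eq.w}, $r=a/a_w$ satisfies $r\preceq1$ and $r_w\prec1$. The element $q=ar\in F$ therefore has
\begin{align*}
q_w=a(1+r_w)\sim\psi_w,\qquad q_w/q\sim1/r\succeq1 .
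\end{align*}
In particular $q$ is steep, by Lemma~\ref{lem.steep}.

Take an $N$-interval around $w$ on which $q$ and $q_w$ have no zeros and $\frac12\le\psi_w/q_w\le2$. The infimum $\alpha\in N$ of $|q|$ on this interval is approached at one end. At that end $\psi$ has a finite limit $b\in N$, and $\psi-b\asymp|q|-\alpha$. Since $0\le\alpha<|q|$ and $q$ is steep, we have $\alpha\prec q$. Hence $\psi-b\asymp q$, contrary to Lemma~\ref{lem.nosteep}.
\end{proof}

\subsection*{Step 4}
Put $z=kw$ and write $Dz=\Phi(\tau,z)$. Then
\begin{align*}
\Phi_z=\psi+k'/k,\qquad\Phi_{zz}=\psi_w/k\sim1 .
\end{align*}
Since $\psi\notin N+I$, we also have $\Phi_z\notin N+I$. Although $k$ need not lie in $F$, the element
\begin{align*}
\Lambda=\psi+D\psi_w/\psi_w
\end{align*}
does, and $\Phi_z-\Lambda\in I$ because $\psi_w/k\asymp1$. It follows that $\Lambda\notin I$ and $\Phi_z\sim\Lambda$. By Lemma~\ref{lem.nosteep} with $b=-k'/k$, the element $\Lambda$ is not steep. So $\Lambda\sim\ell$ for some $\ell\in N^\times$, and $\ell\notin I$. Since $\ell'/\ell-D\Lambda/\Lambda\in I$, Lemma~\ref{lem.time}(ii) gives
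\begin{align}
\ell'/\ell\prec\ell .\label{eq.ell}
\end{align}

Choose $U\ni p$ on whose fibres $(\tau,z)$ is a $C^3$ diffeomorphism and $\Phi$ is $C^2$. Choose an $N$-interval $(c_1,c_2)$ around $z$, inside the image, on which
\begin{align}
\tfrac12\le\Phi_{zz}\le2,\qquad|\Phi_z-\ell|\le\tfrac18\nu|\ell| .\label{eq.strip}
\end{align}
This forces $c_2-c_1\le\frac12\nu|\ell|$. At each endpoint $c_i$ the function $\Phi_z$ has a limit $b_i\in N$, and $\Phi_z-b_i\asymp z-c_i$. Hence
\begin{align}
z-c_1\notin I,\qquad c_2-z\notin I.\label{eq.far}
\end{align}
We move both endpoints inwards by $1/(1+\tau^2)=D\arctan\tau\in N\cap I$. Then \eqref{eq.far} still holds, and \eqref{eq.strip} holds on the closed interval $[c_1,c_2]$, which still contains $z$.

Put $\rho=c_2-c_1$. Then $\rho\notin I$ and $\rho/\ell\preceq1$, so $D(\rho/\ell)\prec\rho$. This says that $\rho'/\rho-\ell'/\ell\prec\ell$. By \eqref{eq.ell} we obtain
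\begin{align}
\rho'/\rho\prec\ell .\label{eq.rho}
\end{align}
Finally put $\bar w=(z-c_1)/\rho\in(0,1)$ and write $D\bar w=\bar\varphi(\tau,\bar w)$. Then
\begin{align*}
\bar\varphi_{\bar w}=\Phi_z-\rho'/\rho,\qquad\bar\varphi_{\bar w\bar w}=\rho\,\Phi_{zz}.
\end{align*}
By \eqref{eq.strip} and \eqref{eq.rho}, we have $|\bar\varphi_{\bar w}-\ell|\le\nu|\ell|$ and $|\bar\varphi_{\bar w\bar w}|\le\nu|\ell|$ on all of $[0,1]$.

It remains to check the signs on the edges. At the point $p$ we have $\bar\varphi=D\bar w\in I$, because $\bar w$ is bounded. On the other hand $|\ell|\bar w\ge\rho\bar w=z-c_1\notin I$. Hence $\bar\varphi\prec\ell\bar w$ at $p$. By the mean value theorem, $\bar\varphi(\tau,0)$ has the sign of $-\ell$. In the same way $\bar\varphi\prec\ell(1-\bar w)$ at $p$, and $\bar\varphi(\tau,1)$ has the sign of $\ell$.

All these statements about the closed strip are first-order properties of $(\lambda,\tau)$. They therefore hold on a cell containing $(\lambda,\tau)$, on which we may assume that $k,\ell,c_1,c_2$ are $C^3$ in $\tau$. Since $\tau\notin M$, the fibres of this cell are open intervals $J_\lambda$. The conditions $\tau\in J_\lambda$, $0<\bar w<1$ now define a chart of type H containing $p$. This proves Theorem~\ref{thm.charts}.\qed

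\begin{remark}
The choice of the slowest time is what ends the process. Without it, the Riccati equations
\begin{align*}
y'=y^2+\frac1{4x^2}+\frac1{4x^2\ln^2x}+\dots
\end{align*}
suggest an endless sequence of logarithmic rescalings. Using a smallest rate of growth to stop such a sequence is an idea from the theory of Hardy fields of finite rank \cite{Ros} and of grounded $H$-fields \cite{ADH}. Passing from local constructions at ideal points to a finite cover follows the pattern of Zariski's local uniformization.
\end{remark}

\section{Transition maps}\label{sec.trans}
In this section and the next, \emph{bounded} means bounded by a constant that depends only on the family $X_\lambda$.

\subsection{Setup}
Fix charts $U_1,\dots,U_l$ from Theorem~\ref{thm.charts} with $\nu=\frac12$. For given $\lambda$, let $d_j$ be the minimum of $1$ and the distance to the complement of $U_{j,\lambda}$. The sets
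\begin{align*}
A_j=\{d_j=\max_id_i\}\cap\Omega^*_\lambda
\end{align*}
cover $\Omega^*_\lambda$, are closed in $\Omega^*_\lambda$, and satisfy $A_j\subset U_{j,\lambda}$.

Take a $C^1$ cell decomposition of the plane compatible with these sets, definably in $\lambda$. Cut its one-dimensional cells in $\Omega^*_\lambda$ at boundedly many points, so that the following holds for each resulting open arc. The field $X$ is either everywhere tangent or everywhere transverse to it, and each side of it borders a single two-dimensional cell. For the second property it suffices to cut the vertical arcs at the limits of the neighboring graphs. We call the cut points and the zero-dimensional cells \emph{vertices}, and the transverse arcs \emph{sections}. Each section is parametrized by $\pm x$ or $\pm y$, with the sign chosen so that $X$ crosses all sections in the same sense. A similar decomposition is used in \cite{DS}.

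A \emph{passage} is a triple $(\Sigma,Z,\Sigma')$ of two sections and a two-dimensional cell, such that some orbit leaves $\Sigma$, runs inside $Z$, and then meets $\Sigma'$. The cell $Z$ borders an arc on one side only, so $\Sigma\ne\Sigma'$. The set $Z\cup\Sigma\cup\Sigma'$ lies in one $A_j$, and hence in one chart. Let $S\subset\Sigma$ be the set of initial points of such orbit arcs. Write $\Gamma_s$ for the arc starting at $s\in S$, and $T(s)\in\Sigma'$ for its endpoint.

\begin{lemma}\label{lem.box}
The set $S$ is an open interval and $T$ is an increasing $C^1$ diffeomorphism onto its image. For $s_1<s_2$ in $S$, the arcs $\Gamma_s$ with $s_1\le s\le s_2$ fill a closed disc $\Delta\subset Z\cup\Sigma\cup\Sigma'$.
\end{lemma}
\begin{proof}
By transversality, $S$ is open and $T$ is $C^1$ with positive derivative. The arcs $\Gamma_{s_1},\Gamma_{s_2}$ and the segments of $\Sigma,\Sigma'$ between them form a Jordan curve. It lies in $Z\cup\Sigma\cup\Sigma'$, which is a simply connected surface with boundary $\Sigma\cup\Sigma'$. Its interior therefore lies in $Z$. The resulting closed disc $\Delta$ contains no equilibrium. By the Poincar\'e--Bendixson theorem every orbit in $\Delta$ leaves it in both directions of time. It can only enter through $\Sigma$ and leave through $\Sigma'$.
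\end{proof}

The slow manifolds in charts of type H need not be definable, and neither need the integrals of $b$. We have to adjoin them for each $\lambda$ separately. A class of expansions of the real field, in a common language, is \emph{uniformly o-minimal} if each formula defines subsets of $\R$ with a number of components that is bounded independently of the structure and of the parameters. Cell decomposition and monotonicity then hold with uniform bounds.

\begin{lemma}\label{lem.pfaff}
Consider a uniformly o-minimal class. To each member adjoin a solution $y:J\to J'$ of an equation $y'=G(x,y)$, where $J,J'$ are open intervals and $G$ is a $C^1$ function on $J\times J'$ defined by a formula from a fixed finite list. Then the new class is uniformly o-minimal.
\end{lemma}

This is a uniform version of the theorems of Khovanskii \cite{Kho} and Speissegger \cite{Sp1}. It is due to Fratarcangeli \cite{Fra} and Fornasiero and Servi \cite{FS}; see Appendix~\ref{appA}. Applying it piecewise, we can also adjoin primitives of continuous definable functions.

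\subsection{Main result}
\begin{theorem}\label{thm.trans}
There are a constant $C$ and a uniformly o-minimal class $(\mathcal R_\lambda)$, obtained from $\Rae$ by boundedly many applications of Lemma~\ref{lem.pfaff}, with the following property. For every $\lambda$ and every passage,
\begin{align*}
T=v^{-1}\circ\beta\circ u .
\end{align*}
Here $u$ and $v$ are increasing $C^1$ coordinates on $\Sigma$ and $\Sigma'$, defined in $\mathcal R_\lambda$ by formulas from a fixed finite list. The map $\beta$ is an increasing $C^1$ diffeomorphism, $|\ln\beta'|\le2$, and the total variation of $\ln\beta'$ is at most $C$.
\end{theorem}

All unbounded contraction and expansion in the family, including that of canards and of delayed loss of stability, is thus carried by the Pfaffian functions $u$ and $v$.

\subsection{Proof of Theorem~\ref{thm.trans}}
We first bring both types of chart to a common form. In type H there is a solution $\gamma:J_\lambda\to(0,1)$ of \eqref{eq.phi} defined on all of $J_\lambda$. Indeed, if $\ell<0$ the strip is forward invariant, and we take a limit of solutions whose initial times tend to $\inf J_\lambda$. The case $\ell>0$ is symmetric. Adjoin $\gamma$ and put
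\begin{align*}
b(\tau)=\varphi_w(\tau,\gamma(\tau)),\qquad V=w-\gamma(\tau).
\end{align*}
By Definition~\ref{def.types}, $|dV/d\tau|\ge\frac12|\ell||V|\ge|\varphi_w-b|$. So in both types we have
\begin{align}
|\varphi_w-b(\tau)|\le\left|\frac{dV}{d\tau}\right|,\qquad|V|\le1,\label{eq.common}
\end{align}
and $dV/d\tau\ne0$ wherever $V\ne0$. Along each orbit arc, $V$ is either strictly monotone or identically zero.

Fix a passage and a chart containing it. Adjoin a primitive $B$ of $b$ on the interval $\tau(Z\cup\Sigma\cup\Sigma')$, and consider the form
\begin{align*}
\omega=\pm e^{-B(\tau)}(dw-\varphi\,d\tau).
\end{align*}
Its kernel is spanned by $X$. We can therefore choose the sign so that $\omega$ is positive on both sections. Adjoin primitives $u$ and $v$ of $\omega$ along $\Sigma$ and $\Sigma'$. There are boundedly many passages, so Lemma~\ref{lem.pfaff} applies and gives the class $(\mathcal R_\lambda)$. By the variational equation of \eqref{eq.phi}, the map $\beta=v\circ T\circ u^{-1}$ satisfies
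\begin{align*}
\ln\beta'(u(s))=R(s):=\int_{\Gamma_s}(\varphi_w-b)\,d\tau .
\end{align*}
By \eqref{eq.common}, $|R|\le2$.

To bound the variation of $R$, fix $s_1<s_2$ in $S$ and let $\Delta$ be as in Lemma~\ref{lem.box}. On $Z\cap\{V\ne0\}$ put
\begin{align*}
\theta=(\varphi_w-b)\,\frac{X\tau}{|XV|},\qquad\text{so that }|\theta|\le1 .
\end{align*}
For $0<|c|\le1$, let $\Theta(c,s)$ be the value of $\theta$ at the point of $\Gamma_s\cap Z$ where $V=c$, and let it be $0$ if there is no such point. Using $V$ as variable of integration gives
\begin{align}
R(s)=\int_{-1}^1\Theta(c,s)\,dc .\label{eq.fubini}
\end{align}

Fix $c\ne0$. The level set $Z\cap\{V=c\}$ is a curve definable in $\mathcal R_\lambda$. It is therefore a union of boundedly many points and open arcs on which $\theta$ is monotone. Such an arc can enter or leave $\Delta$ only through $\Gamma_{s_1}$ or $\Gamma_{s_2}$, and each of these meets the level set at most once. So the arc meets $\Delta$ in at most two components. The map that sends a point of $\Gamma_s$ to $s$ is continuous on $\Delta$ and injective on the level set. It therefore maps each component monotonically onto a subinterval of $[s_1,s_2]$.

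It follows that $\Theta(c,\cdot)$ is monotone on each of boundedly many disjoint intervals, possibly single points, and vanishes elsewhere in $[s_1,s_2]$. Since $|\Theta|\le1$, its variation is at most a constant $C_1$, independent of $\lambda$, $c$, $s_1$ and $s_2$. By \eqref{eq.fubini}, the variation of $R$ is at most $2C_1$.\qed

\section{Limit cycles}\label{sec.cycles}
The \emph{characteristic exponent} of a periodic orbit $\Gamma$ is
\begin{align*}
\chi(\Gamma)=\oint_\Gamma\operatorname{div}X\,dt .
\end{align*}
The number $e^{\chi(\Gamma)}$ is the derivative of the return map. A periodic orbit with $\chi\ne0$ is a hyperbolic limit cycle.

\subsection{Main result}
\begin{theorem}\label{thm.cycles}
For every definable family there is a constant $C$ such that, for all $\lambda$ and all $0<\delta\le1$, the field $X_\lambda$ has at most $C/\delta$ periodic orbits with $|\chi|\ge\delta$.
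\end{theorem}

There is no restriction on the position, the size or the period of the cycles. For \eqref{eq.sf} the bound is independent of $\varepsilon$. The case $\delta=1$ already includes all cycles whose exponent is of order $1/\varepsilon$, as is typical of relaxation oscillations and canard cycles.

\begin{corollary}\label{cor}
For each $n$ there is a constant $C(n)$ such that each of the following systems has at most $C(n)/\delta$ limit cycles with $|\chi|\ge\delta$, for all $0<\delta\le1$.
\begin{itemize}
\item[(a)] A polynomial vector field on $\R^2$ with at most $n$ monomials, of any degree.
\item[(b)] A system $\dot x=\sum_{i=1}^na_ix^{\alpha_i}y^{\beta_i}$, $\dot y=\sum_{i=1}^nb_ix^{\alpha_i}y^{\beta_i}$ on $x,y>0$, with arbitrary real coefficients and exponents.
\item[(c)] A regularization
\begin{align*}
\tfrac12\big(1+\tanh(y/\varepsilon)\big)X^++\tfrac12\big(1-\tanh(y/\varepsilon)\big)X^-
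\end{align*}
of polynomial vector fields $X^\pm$ of degree at most $n$, with any $\varepsilon>0$.
\end{itemize}
\end{corollary}
\begin{proof}
In (b) and (c), take the coefficients, the exponents and $\varepsilon$ as parameters. In (a), write each power $x^k$ as $|x|^k$ or $\operatorname{sgn}(x)|x|^k$, and similarly for $y$. There are finitely many patterns of parities. For each of them, let the exponents be real parameters, and keep the definable set of parameters for which the field is $C^1$.
\end{proof}

For polynomial fields of bounded degree, the theorem of \cite{OAI} is stronger, since it counts all limit cycles. Its bound depends on the degree and so gives none of (a)--(c). In (c) the regularization function is fixed. If it is allowed to vary among smooth monotone functions, the number of limit cycles is unbounded \cite{HK}.

\subsection{Proof of Theorem~\ref{thm.cycles}}
The return maps will be compositions of o-minimal maps with maps that are nearly affine. The o-minimal maps can magnify errors by arbitrarily large factors. The next lemma shows that this does not affect the multipliers at most fixed points.

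\begin{lemma}\label{lem.comp}
Fix $n$, a uniformly o-minimal class of expansions of $\Rae$, and a finite list of formulas. There is a number $N_0$ with the following property. Let $0<\eta\le1/(8n)$, and let
\begin{align*}
h=\beta_n\circ g_n\circ\dots\circ\beta_1\circ g_1
\end{align*}
be a composition of increasing $C^1$ diffeomorphisms between intervals. Suppose that the $g_i$ are defined by formulas from the list, in one member of the class, and that each $\ln\beta_i'$ has oscillation at most $\eta$. Then among any $N_0$ fixed points of $h$ there is one with $|\ln h'|\le5n\eta$.
\end{lemma}

The proof is in Appendix~\ref{appB}.

Each vertex and each tangent arc lies on a single orbit, so boundedly many periodic orbits meet them. Consider any other periodic orbit. By the Jordan curve theorem it crosses each section at most once. It cannot stay in one cell, because $\tau$ is strictly monotone along orbits there. It therefore runs through a cyclic sequence of passages of bounded length. There are boundedly many such sequences, so it suffices to count the orbits that follow one of them.

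Let $T_i=v_i^{-1}\circ\beta_i\circ u_i$, $i=1,\dots,n$, be the transition maps of this sequence, as in Theorem~\ref{thm.trans}. By Lemma~\ref{lem.box}, the return map $T_n\circ\dots\circ T_1$ is defined on an interval. In the coordinate $v_0:=v_n$ it is the map $h$ of Lemma~\ref{lem.comp}, with
\begin{align*}
g_i=u_i\circ v_{i-1}^{-1}.
\end{align*}
The orbits in question correspond to distinct fixed points of $h$, and $\ln h'=\chi$ at these points.

Put $\eta=\delta/(8n)$. The functions $\ln\beta_i'$ are continuous, and the sum of their variations is at most $nC$. We can therefore cut the domain of $h$ into at most $1+nC/\eta$ intervals, on each of which every $\ln\beta_i'$ has oscillation at most $\eta$. Since $5n\eta<\delta$, Lemma~\ref{lem.comp} shows that each interval contains fewer than $N_0$ fixed points with $|\chi|\ge\delta$. The total is at most $N_0(1+8n^2C/\delta)$.\qed

\section{Conclusion}
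For planar systems built from restricted analytic functions, exponentials and logarithms, the programme of \cite{Kri} can always be completed. Finitely many charts suffice, and only two normal forms occur. The charts are accurate enough to control the transition maps and the uniformly hyperbolic limit cycles over the whole parameter space.

The results have limits. The charts form a finite open cover. We do not glue them into a blown-up manifold, and we do not derive asymptotic expansions in them. The constants are not effective. Theorem~\ref{thm.cycles} gives no bound for cycles whose multipliers are arbitrarily close to $1$, so the full fewnomial version of Hilbert's 16th problem is not settled here. Finally, Steps 3 and 4 use the fact that there is only one direction transverse to the flow. Systems in higher dimension, such as the earthquake model of \cite{BBK}, will need further ideas.

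\appendix
\section{Proofs of Lemmas~\ref{lem.rank} and~\ref{lem.pfaff}}\label{appA}
Let $\Ran$ be the real field with restricted analytic functions. We use three published results.
\begin{itemize}
\item[(A1)] Every function definable in $\Rae$ is given piecewise by finitely many terms, formed from real constants, the ring operations, restricted analytic functions, $\exp$ and $\ln$ \cite[Section 4]{DMM}.
\item[(A2)] Let $M\subset F$ be models of the theory of $\Ran$, where $F$ is the $\Ran$-definable closure of $M$ and $r$ further elements. Then the group of $\asymp$-classes of $F^\times$, modulo those of $M^\times$, has rational rank at most $r$. See \cite[Section 3]{DMM}; this is also a case of the Wilkie inequality \cite[Section 5]{vdD2}.
\item[(A3)] Let $\mathbb K$ be a definably complete Baire expansion of an ordered field, and let $\mathbb K_0$ be an o-minimal reduct that expands the field. Then $\mathbb K_0$ stays o-minimal when one adjoins Rolle leaves, definable in $\mathbb K$, of nonsingular $C^1$ one-forms definable in $\mathbb K_0$. Ultraproducts of expansions of the real field are definably complete and Baire \cite{FS}; see also \cite{Fra}.
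\end{itemize}
A \emph{Rolle leaf} of a one-form on an open set is a closed connected integral hypersurface such that every definable $C^1$ path with both endpoints on it is somewhere tangent to the kernel of the form.

\begin{proof}[Proof of Lemma~\ref{lem.rank}]
By (A1) there is a list $e_1,\dots,e_r\in K$ that contains $x,y,P,Q$, in which each entry is $x$, $y$, an element of $M$, or is obtained from earlier entries by $\exp$, by $\ln$, or by an $\Ran$-definable function. Let $F$ be the $\Ran$-definable closure of $M$ and this list. It has finite rank by (A2).

An $\Ran$-definable function agrees on each cell of a suitable decomposition with a $C^1$ function on a neighborhood of that cell, whose derivatives are again $\Ran$-definable. By the chain rule and induction, $\partial_xe_i$ and $\partial_ye_i$ lie in $F$. By the chain rule again, $F$ is closed under $\partial_x$ and $\partial_y$.

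For $g\in F$, the field $F(e^g)$ is also closed under both derivations. Its transcendence degree over $F$ is at most one, so the rational rank increases by at most one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.pfaff}]
A class is uniformly o-minimal if and only if all its ultraproducts are o-minimal. The graph of the solution $y$ separates $J\times J'$. A path transverse to the kernel of $dy-G\,dx$ can cross this graph in only one direction, so the graph is a Rolle leaf. By \L o\'s's theorem it gives a Rolle leaf in every ultraproduct of the new class. Now apply (A3), with $\mathbb K_0$ the corresponding ultraproduct of the old class.
\end{proof}

\section{Proof of Lemma~\ref{lem.comp}}\label{appB}
Here \emph{bounded} means bounded in terms of $n$, the class and the list of formulas. Let $s_0<\dots<s_r$ be fixed points of $h$, with $r$ large. Let $x_{i,k}$ be the image of $s_k$ just before $\beta_i$ is applied, and put $y_{i,k}=\beta_i(x_{i,k})$.

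\subsection*{Step 1: Logarithmic coordinates}
Color a triple $j<k<l$ by recording, for each $i$, whether $x_{i,l}-x_{i,k}\ge x_{i,k}-x_{i,j}$. By Ramsey's theorem we may pass to a subsequence, still as long as we wish, on which the color is constant. Let $c_i$ be any value of $\ln\beta_i'$.

If the inequality holds for $i$, then $x_{i,k+1}-x_{i,0}\ge2(x_{i,k}-x_{i,0})$. In this case we use the coordinates
\begin{align*}
\ln(x-x_{i,0})\qquad\text{and}\qquad\ln(y-y_{i,0})-c_i
\end{align*}
on the domain and the range of $\beta_i$. If the inequality fails, then $x_{i,r}-x_{i,k-1}\ge2(x_{i,r}-x_{i,k})$, and we use
\begin{align*}
-\ln(x_{i,r}-x)\qquad\text{and}\qquad-\ln(y_{i,r}-y)+c_i .
\end{align*}
Discard $s_0$ and $s_r$, restrict to $[s_1,s_{r-1}]$, and keep the same symbols in the new coordinates. The map $h$ is only conjugated, so its multipliers are unchanged. The $g_i$ are still defined by formulas from a fixed finite list. By the mean value theorem we now have
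\begin{align}
|\beta_i(x)-x|\le\eta,\qquad|\ln\beta_i'|\le\eta,\qquad x_{i,k+1}-x_{i,k}\ge\ln2 .\label{eq.near}
\end{align}
Extend each $g_i$ by affine functions to a $C^1$ diffeomorphism of $\R$. Extend each $\beta_i$ by translations to a homeomorphism of $\R$. The extended $\beta_i$ still move points by at most $\eta$.

\subsection*{Step 2: The slowest coordinate}
Put $G_i=g_i\circ\dots\circ g_1$. By \eqref{eq.near} we have $y_{i,k-1}<x_{i,k}<y_{i,k+1}$. Induction on $i$ then gives
\begin{align*}
x_{i,k-i+1}\le G_i(s_k)\le x_{i,k+i-1},\qquad n<k<r-n .
\end{align*}
Keep only every $2n$-th of these points $s_k$. Their images under each $G_i$ are then more than $1$ apart, since $2\ln2>1$.

The line splits into boundedly many intervals, on each of which one of the derivatives $G_1',\dots,G_n'$ is the smallest. Choose an interval that contains many of the remaining points, let $G_j'$ be the smallest derivative there, and use $\sigma=G_j(s)$ as coordinate. With
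\begin{align*}
\Psi_i=G_i\circ G_j^{-1},\qquad A_i=\Psi_i^{-1}\circ\beta_i\circ\Psi_i,\qquad H=G_j\circ G_n\circ G_j^{-1},
\end{align*}
we have the identity
\begin{align}
G_j\circ h\circ G_j^{-1}=H\circ A_n\circ\dots\circ A_1 .\label{eq.factor}
\end{align}
On the chosen interval, $0<1/\Psi_i'\le1$.

Split this interval into boundedly many pieces such that, on each piece, $H'$ is monotone, each $\Psi_i$ is $C^2$, and each $|(1/\Psi_i')'|$ is either always $\le1$ or always $>1$. A piece of the second kind has length at most $1$, so it contains at most one of our points. If $r$ is large enough, we therefore find five of our fixed points $\sigma_1<\dots<\sigma_5$, more than $1$ apart, such that on $[\sigma_1,\sigma_5]$
\begin{align}
\Psi_i'\ge1,\qquad|\Psi_i''|\le(\Psi_i')^2,\qquad H'\text{ is monotone}.\label{eq.good}
\end{align}

\subsection*{Step 3: The multiplier}
Let $\sigma\in[\sigma_2-\frac12,\sigma_4+\frac12]$. The values $\Psi_i(A_i(\sigma))$ and $\Psi_i(\sigma)$ differ by at most $\eta$. Since $\Psi_i'\ge1$, we get $|A_i(\sigma)-\sigma|\le\eta$. The second inequality in \eqref{eq.good} says that $\ln\Psi_i'$ is $1$-Lipschitz as a function of $\Psi_i$. Hence
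\begin{align}
|\ln A_i'(\sigma)|\le|\ln\beta_i'(\Psi_i(\sigma))|+|\ln\Psi_i'(\sigma)-\ln\Psi_i'(A_i(\sigma))|\le2\eta,\label{eq.A}
\end{align}
wherever $\beta_i$ is differentiable. This includes the points visited by our fixed points.

For $k=2,3,4$ put $\tilde\sigma_k=A_n\circ\dots\circ A_1(\sigma_k)$. Then $|\tilde\sigma_k-\sigma_k|\le n\eta\le\frac18$, and $H(\tilde\sigma_k)=\sigma_k$ by \eqref{eq.factor}. The reciprocals of the slopes of the chords of $H$ over $[\tilde\sigma_2,\tilde\sigma_3]$ and $[\tilde\sigma_3,\tilde\sigma_4]$ therefore lie in $[1-2n\eta,1+2n\eta]$. Since $H'$ is monotone, $H'(\tilde\sigma_3)$ lies between these two slopes. As $2n\eta\le\frac14$, this gives $|\ln H'(\tilde\sigma_3)|\le3n\eta$. Together with \eqref{eq.factor} and \eqref{eq.A} we obtain $|\ln h'|\le5n\eta$ at the fixed point corresponding to $\sigma_3$.\qed

\end{document}
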